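# Balanced rounding: a (25/9+ε)-approximation for Euclidean k-means and a (5/3+ε)-approximation for Euclidean k-median

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic polynomial-time algorithms that approximate Euclidean $k$-means within $25/9+\varepsilon\approx2.778$ and Euclidean $k$-median within $5/3+\varepsilon\approx1.667$, for arbitrary $k$ and in arbitrary dimension. The best previous ratios were $11/3+\varepsilon\approx 3.667$ and $1.71955$, both randomized. Both results come from one rounding theorem, in which each fractional center chooses nearby replacements that are balanced around it. We also obtain a $1.4326$-approximation for Euclidean facility location. Finally, we show that the Peng–Wei semidefinite program certifies the $k$-means optimum within an absolute constant on every input.

## 1. Introduction

Let $\mathcal C$ be a finite multiset of *clients* in $\mathbb Q^d$, and fix a rational $p\in[1,2]$. We seek a set $S$ of at most $k$ centers minimizing
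$$\operatorname{cost}(S)=\sum_{j\in\mathcal C}\operatorname{dist}(j,S)^p .$$
The case $p=2$ is $k$-means and $p=1$ is $k$-median. In the *continuous* problem the centers are arbitrary. In the *discrete* problem they come from a given finite set $\mathcal F\subset\mathbb Q^d$ of *facilities*. Both $k$ and $d$ are part of the input.

Iguchi, Mixon, Peterson and Villar [12] sought $k$-means algorithms that certify the quality of their own output. They used the Peng–Wei relaxation [16] to certify optimality for separated planted clusters. On arbitrary data the problem is APX-hard (see [9]), so the question becomes how closely the optimum can be found and certified. The main previous ratios are as follows, with additive $\varepsilon$'s omitted.

| Reference | Euclidean $k$-means | Euclidean $k$-median |
|---|---|---|
| Kanungo et al. [14] | 9 | |
| Ahmadian et al. [1] | 6.357 | 2.633 |
| Cohen-Addad et al. [7] | 5.912 | 2.406 |
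| Cohen-Addad et al. [8] | | 2 |
| Charikar et al. [6]; Byrka et al. [4] | 4 | |
| Anand et al. [2] | $3+\ln 2\approx3.694$ | |
| Byrka et al. [5], October 2026 | $11/3\approx3.667$ | 1.71955 |
| **This paper** | $\mathbf{25/9\approx2.778}$ | $\mathbf{5/3\approx1.667}$ |

For general metrics, ratios below $1+8/e\approx 3.943$ and $1+2/e\approx1.736$, respectively, are NP-hard to achieve (see [5]).

**Theorem 1.** For every fixed rational $p\in[1,2]$ and $\varepsilon>0$, there is a deterministic polynomial-time algorithm that returns at most $k$ centers of cost at most $\big((5/3)^p+\varepsilon\big)\mathrm{OPT}$. This holds for both the discrete and the continuous problem.

The guarantee has no failure probability. Each run therefore also gives a lower bound on OPT within the same factor.

The core of the proof is the following rounding theorem. We write $y(T)=\sum_{f\in T}y_f$.

**Theorem 2.** Given rational $y\in[0,1]^{\mathcal F}$ with $y(\mathcal F)\ge1$, one can sample in expected polynomial time a set $O\subseteq\mathcal F$ with the following properties.

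1. $\Pr[f\in O]=y_f$ for every $f\in\mathcal F$.
2. For every point $j\in\mathbb R^d$, every probability vector $x\le y$, and every $0<p\le2$,
$$\mathbb E\operatorname{dist}(j,O)^p\le(5/3)^p\sum_f x_f|j-f|^p .$$

Section 6 gives two further results. The first is a $1.4326$-approximation for Euclidean uncapacitated facility location, improving on $1.4561$ [5]. The second is a constant bound on the integrality gap of the Peng–Wei relaxation.

### The idea, and what is borrowed

We use the iterative rounding framework and client potential of Byrka, Guo, Hu, Li, Wan and Wang [4]. There, each fractional facility $f$ selects its nearest unit of fractional facilities, and $f$ is deleted when one of them opens. The bad case is that the replacements lie on the far side of $f$ from a client.

For example, put $y=1/2$ on the odd integers and a client at $0$. Facility $1$ may select $\{1,3\}$, and facility $-1$ may select $\{-1,-3\}$. The potential then requires the factor $11/3$. If each facility splits its choice equally between its two neighbors, the requirement drops to $13/5$.

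Our new ingredient is a rule that enforces such balance in every dimension, without looking at the clients. The displacement $w$ from a facility to its replacement is drawn from a distribution minimizing
$$\mathbb E|w|^2+\tfrac13|\mathbb Ew|^2 .$$
Section 2 proves the geometric inequality that this rule satisfies, and Section 3 deduces Theorem 2.

Sections 4 and 5 enforce the budget $k$ deterministically. Large moves are split, as in the randomized conversion of [5]. The rest of our conversion is different. We bound the excess number of centers in terms of $\sum_f y_f(1-y_f)$, and absorb it by adapting the center-deletion argument of Cohen-Addad, Klein and Mathieu [10].

Throughout, $\alpha=25/9$ and $t_+=\max(t,0)$. For $p=2$ all computations are exact. For other $p$, costs are evaluated to polynomially many bits, and the comparisons below leave room for this error.

## 2. The geometric inequality

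Define
$$\psi(a,a')=\tfrac56|a|^2+\tfrac{17}{18}|a'|^2-\tfrac32\langle a,a'\rangle .$$
We will use two features of $\psi$: we have $\frac56+\frac{17}{18}=\alpha-1$, and the inner product has a negative coefficient.

**Lemma 3.** Let $w$ be a finitely supported random vector with mean $\mu$. Let $v$ be a vector such that, almost surely,
$$|w|^2+\tfrac23\langle\mu,w\rangle\le|v|^2+\tfrac23\langle\mu,v\rangle. \tag{1}$$
Then for every vector $a$, with $a'=a+v$,
$$\mathbb E\big(|a+w|^2-\alpha|a|^2\big)_+\le\psi(a,a')+\big(|a'|^2-\alpha|a|^2\big)_+ .$$

*Proof.* Let $X=|a+w|^2-\alpha|a|^2$, let $I$ be the indicator of $X>0$, and put
$$P=\mathbb EI,\qquad \xi=w-\mu,\qquad \zeta=\mathbb E[I\xi],\qquad \tau=\frac{2+P}3,\qquad m=5-2P .$$

*Step 1: add a multiple of the hypothesis.* Let $R\ge0$ be the right side of (1) minus the left side. Expanding gives
$$\begin{aligned}
X&=|\xi|^2+2\langle a+\mu,\xi\rangle+|\mu|^2+2\langle a,\mu\rangle-\tfrac{16}9|a|^2,\\
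R&=|v|^2+\tfrac23\langle\mu,v\rangle-\tfrac53|\mu|^2-|\xi|^2-\tfrac83\langle\mu,\xi\rangle .
\end{aligned}$$
Set $\lambda=\tau+\frac34(I-P)$. Then $\mathbb E\lambda=\tau$ and $\mathbb E[\lambda\xi]=\frac34\zeta$. Also,
$$\lambda-I=\frac{5(1-P)}{12}\ \text{ if } I=1,\qquad \lambda-I=\frac{8-5P}{12}\ \text{ if } I=0 .$$
In particular $\lambda\ge0$, so $\mathbb EX_+\le\mathbb E[IX+\lambda R]$. The terms $\langle\mu,\zeta\rangle$ cancel, and $\frac53\tau-P=\frac29m$. Hence
$$\mathbb EX_+\le\tau|v|^2-\tfrac{16}9P|a|^2+\Big\{2\langle a,\zeta\rangle-\mathbb E\big[(\lambda-I)|\xi|^2\big]\Big\}+\Big\{2\big\langle\mu,\tfrac\tau3v+Pa\big\rangle-\tfrac{2m}9|\mu|^2\Big\}. \tag{2}$$

*Step 2: complete the squares.* Suppose $0<P<1$. Since $\mathbb E[(1-I)\xi]=-\zeta$, Cauchy–Schwarz gives
$$\mathbb E[I|\xi|^2]\ge\frac{|\zeta|^2}{P},\qquad \mathbb E[(1-I)|\xi|^2]\ge\frac{|\zeta|^2}{1-P}.$$
Therefore
$$\mathbb E\big[(\lambda-I)|\xi|^2\big]\ge\frac{5(1-P)^2+P(8-5P)}{12P(1-P)}|\zeta|^2=\frac{m|\zeta|^2}{12P(1-P)} .$$
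So the first brace in (2) is at most $12P(1-P)|a|^2/m$. This also holds for $P\in\{0,1\}$, because then $\zeta=0$. The second brace is at most
$$\frac9{2m}\Big|\frac\tau3v+Pa\Big|^2=\frac{|(2+P)a'+(8P-2)a|^2}{18m}.$$
Thus
$$18m\,\mathbb EX_+\le6m(2+P)|a'-a|^2+\big(216P(1-P)-32Pm\big)|a|^2+|(2+P)a'+(8P-2)a|^2 .$$
Subtracting $18m\psi(a,a')=m\big(15|a|^2+17|a'|^2-27\langle a,a'\rangle\big)$ gives
$$18m\big(\mathbb EX_+-\psi(a,a')\big)\le c_0|a|^2+c_1\langle a,a'\rangle+c_2|a'|^2, \tag{3}$$
where
$$c_0=-11+60P-100P^2,\qquad c_1=7-38P+40P^2,\qquad c_2=-21+44P-11P^2 .$$

*Step 3: check four quadratics.* We have $|\langle a,a'\rangle|\le\frac56|a|^2+\frac3{10}|a'|^2$. So the right side of (3) is at most $e_0|a|^2+e_2|a'|^2$, where
$$e_0=c_0+\tfrac56|c_1|,\qquad e_2=c_2+\tfrac3{10}|c_1| .$$
Each of the following polynomials has negative leading coefficient and negative discriminant, and so is negative for all $P$.

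| Expression | Polynomial | Discriminant |
|---|---|---|
| $6c_0+5c_1$ | $-31+170P-400P^2$ | $-20700$ |
| $6c_0-5c_1$ | $-101+550P-800P^2$ | $-20700$ |
| $9c_0+25c_2+15c_1$ | $-519+1070P-575P^2$ | $-48800$ |
| $9c_0+25c_2-15c_1$ | $-729+2210P-1775P^2$ | $-291800$ |

The first two rows give $e_0<0$. The last two give $e_0+\alpha e_2=c_0+\frac{25}9c_2+\frac53|c_1|<0$. On $[0,1]$ we also have $c_2\le12$ and $|c_1|\le9$, so $e_2<54\le18m$.

If $e_2\le0$, then $e_0|a|^2+e_2|a'|^2\le0$. Otherwise,
$$e_0|a|^2+e_2|a'|^2\le e_2\big(|a'|^2-\alpha|a|^2\big)\le18m\big(|a'|^2-\alpha|a|^2\big)_+ .$$
In both cases (3) proves the lemma. ∎

## 3. Balanced rounding

### 3.1 Balanced distributions

For a facility $f$ and a nonempty $G\subseteq\mathcal F$, let $\pi(f,G)$ be a probability distribution on $G$ minimizing
$$\sum_{g\in G}\pi_g|g-f|^2+\frac13\Big|\sum_{g\in G}\pi_g(g-f)\Big|^2 .$$
This is a convex quadratic program, so a rational minimizer can be computed in polynomial time [15]. If $f\in G$, the unique minimizer is the point mass at $f$.

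Let $\mu=\sum_g\pi_g(g-f)$. The partial derivative of the objective in $\pi_g$ is $|g-f|^2+\frac23\langle\mu,g-f\rangle$. At an optimum, every point in the support minimizes this derivative over $G$. Hence (1) holds for $w=h-f$, where $h\sim\pi(f,G)$, and $v=g-f$, for any $g\in G$.

Applying Lemma 3 with $a=f-j$, we obtain for every $j\in\mathbb R^d$ and every $g\in G$:
$$\mathbb E_{h\sim\pi(f,G)}\big(|h-j|^2-\alpha|f-j|^2\big)_+\le\psi(f-j,g-j)+\big(|g-j|^2-\alpha|f-j|^2\big)_+ . \tag{4}$$

### 3.2 States and moves

The vector $y$ stays fixed. A *state* is a pair $(O,U)$ of disjoint sets, the open and the undecided facilities. We start at $(\emptyset,\operatorname{supp}y)$ and stop when $U=\emptyset$. Write $Y=y(U)$.

In a given state, run the following *consumption process* separately for each $f\in U$. Every $g\in U$ starts with supply $y_g$. At time $t\in[0,Y)$, let $G_f(t)$ be the set of facilities with positive remaining supply. Consume supply at total rate one, divided according to $\pi(f,G_f(t))$.

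Let $q_{fg}$ be the amount of $g$ consumed by time $\min(1,Y)$. Since $f$ consumes itself first,
$$0\le q_{fg}\le y_g,\qquad q_{ff}=y_f,\qquad \sum_gq_{fg}=\min(1,Y).$$
The process has at most $|U|$ phases. Their lengths solve a triangular linear system whose entries come from $y$ and the distributions $\pi$. So $q$ is computable in polynomial time.

A *move* $(g,T)$ adds $g$ to $O$ and deletes $T$ from $U$. We use the following weighted moves.

- For $g\in U$ and $\theta\in[0,y_g)$, let $T=\{f\in U:q_{fg}>\theta\}$. This set contains $g$. The weight of $(g,T)$ is the length of the set of $\theta$ that produce $T$.
- If $Y<1$, there is also a *null move* $(\bot,U)$ of weight $1-Y$. It opens nothing and deletes everything.

There are $O(|U|^2)$ moves, and each one shrinks $U$. The weights satisfy:

**(M1)** The moves opening $g$ have total weight at least $y_g$.

**(M2)** For $f\ne g$, the moves opening $g$ and deleting $f$ have total weight exactly $q_{fg}$.

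For the moves just defined, (M1) is an equality, and each $f\in U$ is deleted with total weight exactly $1$. Section 4 uses a modified family that still satisfies (M1) and (M2).

The *drift* of a function $\Gamma$ of the state is
$$\mathcal D\Gamma=\sum_{\text{moves}}\text{weight}\cdot\big(\Gamma(\text{new state})-\Gamma(\text{current state})\big).$$

### 3.3 The client potential

Fix a point $j$ and a probability vector $x\le y$. Put $a_f=f-j$, $D_f=|a_f|^2$ and $D_O=\operatorname{dist}(j,O)^2$. For a function $\varphi$ on $[0,\infty)$, define
$$\Phi^\varphi(O,U)=\sum_{f\in U}x_f\,\varphi\big(\min(\alpha D_f,D_O)\big)+\big(1-x(U)\big)\varphi(D_O).$$

In the initial state, $D_O=\infty$ and $x(U)=1$, and the last term is read as $0$. That state has no null move, so $O\neq\emptyset$ in all later states. The initial value of $\Phi^\varphi$ is $\sum_fx_f\varphi(\alpha D_f)$, and its final value is $\varphi(D_O)$.

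**Lemma 4.** Suppose the moves satisfy (M1) and (M2), and the null move has weight $(1-Y)_+$. Then $\mathcal D\Phi^\varphi\le0$ for $\varphi(t)=t^{p/2}$, for every $0<p\le2$.

*Proof.* It suffices to treat $\varphi(t)=\min(t,B)$ for each $B>0$. Indeed, large $B$ gives the case $p=2$. For $r=p/2<1$ we have
$$t^r=r(1-r)\int_0^\infty\min(t,B)B^{r-2}\,dB,$$
and the drift is linear in $\varphi$.

Put
$$b=\min(B,D_O),\qquad K=\{f\in U:\alpha D_f<b\},\qquad z=x(K),\qquad c=\sum_{f\in K}x_fD_f .$$
Then $\Phi^\varphi=\alpha c+(1-z)b$ and $z\le\min(1,Y)$.

*One move.* After a move $(g,T)$, the value $b$ becomes $b'=\min(b,D_g)$, where $D_\bot=\infty$. The $x$-mass outside $K$ then pays at most $b'$ per unit. A facility $f\in K$ pays $b'$ per unit if $f\in T$, and $\min(\alpha D_f,D_g)$ otherwise. So the change in $\Phi^\varphi$ is at most
$$-(1-z)(b-D_g)_+-\sum_{f\in K}x_f(\alpha D_f-D_g)_++\sum_{f\in K\cap T}x_f\big(\min(b,D_g)-\alpha D_f\big)_+ . \tag{5}$$

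*Gains.* By (M1) and $x\le y$, the first two terms of (5) contribute at most
$$-(1-z)(zb-c)-\sum_{f,g\in K}x_fx_g(\alpha D_f-D_g)_+ \tag{6}$$
to the drift.

*Losses.* Fix $f\in K$. Its term in the last sum of (5) vanishes when $g=f$. By (M2), it contributes $x_f$ times
$$\sum_{g\in U}q_{fg}\big(\min(b,D_g)-\alpha D_f\big)_++(1-Y)_+(b-\alpha D_f).$$
Split the consumption process of $f$ at time $z$. Before time $z$, bound $\min(b,D_g)$ by $D_g$. Afterwards, bound it by $b$. The last display is then at most
$$\int_0^zH_f(t)\,dt+(1-z)(b-\alpha D_f),\qquad H_f(t)=\mathbb E_{h\sim\pi(f,G_f(t))}(D_h-\alpha D_f)_+ . \tag{7}$$

List $K$ as $g_1,g_2,\dots$ in the order in which the process of $f$ exhausts them. Put $s_0=0$ and $s_i=x_{g_1}+\dots+x_{g_i}$. Supply is consumed at rate one, so $g_i$ is not exhausted before time $y_{g_1}+\dots+y_{g_i}\ge s_i$. Thus $g_i\in G_f(t)$ for $t\in[s_{i-1},s_i)$. Applying (4) with $g=g_i$ on that interval gives
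$$\int_0^zH_f(t)\,dt\le\sum_{g\in K}x_g\big[\psi(a_f,a_g)+(D_g-\alpha D_f)_+\big]. \tag{8}$$

*Total.* Combining (6), (7) and (8),
$$\begin{aligned}
\mathcal D\Phi^\varphi&\le-(1-z)(zb-c)+(1-z)(zb-\alpha c)+\sum_{f,g\in K}x_fx_g\big[\psi(a_f,a_g)+D_g-\alpha D_f\big]\\
&=-(\alpha-1)(1-z)c+\Big(\frac56+\frac{17}{18}+1-\alpha\Big)zc-\frac32\Big|\sum_{f\in K}x_fa_f\Big|^2 .
\end{aligned}$$
The middle coefficient is zero, and the other two terms are nonpositive. ∎

**Proof of Theorem 2.** Repeatedly choose a move with probability proportional to its weight. The process stops within $|\mathcal F|$ steps.

For $f\in U$, the quantity $\mathbf 1[f\in O]+y_f\mathbf 1[f\in U]$ has drift $y_f-y_f\cdot1=0$. It is constant once $f$ leaves $U$. It is therefore a martingale, which proves part 1.

By Lemma 4, $\Phi^\varphi$ is a supermartingale for $\varphi(t)=t^{p/2}$. Comparing its initial and final values proves part 2, since $\alpha^{p/2}=(5/3)^p$. ∎

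## 4. Deterministic rounding with few extra centers

A *fractional solution* is a rational pair $(x,y)$ with $0\le x_{jf}\le y_f\le1$ and $\sum_fx_{jf}=1$ for every client $j$. Put
$$\operatorname{val}(x)=\sum_{j,f}x_{jf}|j-f|^p,\qquad \Theta_0=\sum_fy_f(1-y_f).$$

**Lemma 5.** Given a fractional solution and a fixed rational $\delta\in(0,1)$, one can find deterministically, in polynomial time, a set $O\subseteq\mathcal F$ with
$$\operatorname{cost}(O)\le(1+2\delta)(5/3)^p\operatorname{val}(x),\qquad |O|\le y(\mathcal F)+\delta\Theta_0+30\delta^{-3}.$$

*Proof.* If $\Theta_0=0$ or $\operatorname{val}(x)=0$, return $\{f:y_f=1\}$. Otherwise let $L=2/\delta$. For a state $(O,U)$, put
$$\Theta=\sum_{f\in U}y_f(1-y_f),\qquad Z=|O|+y(U)+\frac\Theta L-y(\mathcal F)-\frac{\Theta_0}L .$$
Initially $Z=0$.

For a move $(g,T)$ of weight $\omega$, let $u=1-y_g$ and $s=y(T\setminus\{g\})$. For the null move, let $u=0$ and $s=Y<1$. Each move changes $|O|+y(U)$ by $u-s$. The moves of Section 3.2 satisfy
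$$\sum\omega u=\Theta,\qquad\sum\omega s=\sum_{f\in U}y_f(1-q_{ff})=\Theta .$$

*Splitting.* For each non-null move, partition $T\setminus\{g\}$ greedily into at most $1+s/L$ parts, each of $y$-mass at most $L+1\le2L$. If $T=\{g\}$, use one empty part. Replace the move by the moves $(g,T'\cup\{g\})$, one for each part $T'$, each with the original weight.

The new family satisfies (M1) and (M2). Each $f\in U$ is deleted with total weight at least $1$. For the new family,
$$s\le2L,\qquad\sum\omega s=\Theta,\qquad\sum\omega u\le\Theta+\Theta/L,\qquad\mathcal D\Theta\le-\Theta .$$
It follows that $\mathcal DZ\le0$.

*Second moment.* A move changes $Z$ by
$$\Delta Z=u\Big(1-\frac{y_g}L\Big)-\sum_{f\in T\setminus\{g\}}y_f\Big(1+\frac{1-y_f}L\Big)\in[-2s,\,u],$$
where the first term is absent for the null move. Hence $(\Delta Z)^2\le u+8Ls$, and
$$\sum\omega(\Delta Z)^2\le2\Theta+8L\Theta\le10L\Theta .$$
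We also have $(Z+\Delta Z)_+^2\le Z_+^2+2Z_+\Delta Z+(\Delta Z)^2$. So the function $W=Z_+^2+10L\Theta$ has nonpositive drift.

*Choosing moves.* Let $\Phi$ be the sum of the client potentials with $\varphi(t)=t^{p/2}$. The initial values of $\Phi$ and $W$ are $\Phi_0=(5/3)^p\operatorname{val}(x)$ and $W_0=10L\Theta_0$. By Lemma 4,
$$\Gamma=\Phi/\Phi_0+\delta W/W_0$$
has nonpositive drift. So in every state with $U\ne\emptyset$, some move does not increase $\Gamma$.

Evaluate all the polynomially many moves, and take one that increases $\Gamma$ by at most $\delta/|\mathcal F|$. At termination, $\Gamma\le1+2\delta$ and $\Phi=\operatorname{cost}(O)$. This gives the cost bound.

It also gives $Z_+^2\le3W_0/\delta=60\Theta_0/\delta^2$. Therefore
$$|O|-y(\mathcal F)=\frac{\Theta_0}L+Z\le\frac{\delta\Theta_0}2+\frac{\sqrt{60\Theta_0}}\delta\le\delta\Theta_0+\frac{30}{\delta^3},$$
where the last step is the AM–GM inequality. ∎

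## 5. Opening at most k centers

We first treat the discrete problem. We may assume $2\le k<|\mathcal F|$. Fix a rational $\eta\in(0,1/10]$ and an optimal solution $S^*$ with exactly $k$ centers.

### 5.1 A reference solution

Call a $k$-set $A\subseteq\mathcal F$ *stable* if no swap of one center lowers its cost by more than $(\eta/k)\operatorname{cost}(A)$. Local search finds a stable set in polynomial time. Indeed, each accepted swap can be required to multiply the cost by at most $1-\eta/(2k)$, and all positive costs lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$ in the input length.

Fix a stable $A$. Let $\sigma(j)\in A$ and $\sigma^*(j)\in S^*$ be nearest centers to client $j$, at distances $d_j$ and $d_j^*$. The next bound is standard [3, 11], and we include its proof for completeness.

**Lemma 6.** $\operatorname{cost}(A)\le2100\,\mathrm{OPT}$.

*Proof.* Map each $o\in S^*$ to a nearest point $\kappa(o)\in A$. Pair each point of $A$ that has exactly one preimage with that preimage. If $k'$ points of $S^*$ remain, then at least $k'/2$ points of $A$ have no preimage. Pair the remaining points of $S^*$ with these, using each at most twice.

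For each pair $(a,o)$, consider swapping $a$ for $o$. Send the clients with $\sigma^*(j)=o$ to $o$. Send every other client of $a$ to $\kappa(\sigma^*(j))$, which differs from $a$ and is within distance $2d_j^*+d_j$. Summing the $k$ stability inequalities gives
$$-\eta\operatorname{cost}(A)\le\mathrm{OPT}-\operatorname{cost}(A)+2\sum_j\big[(2d_j^*+d_j)^p-d_j^p\big].$$
Distinguishing whether $20d_j^*\le d_j$, we get $(2d_j^*+d_j)^p\le1.21\,d_j^p+484\,(d_j^*)^p$. Hence $0.48\operatorname{cost}(A)\le969\,\mathrm{OPT}$. ∎

### 5.2 Distance from the reference solution buys spare centers

**Lemma 7.** There are an integer $\ell\in[0,k]$ and a set $S\subseteq\mathcal F$ with
$$|S|\le k-\lfloor\eta^3\ell/3\rfloor,\qquad|S\,\triangle\,A|\le4\ell,\qquad\operatorname{cost}(S)\le(1+38\eta)\mathrm{OPT}+22\eta\operatorname{cost}(A).$$

*Proof.* For $o\in S^*$, let $\nu(o)$ be a nearest other point of $S^*$, and let $r(o)=|o-\nu(o)|$. The open balls $B_o$ with center $o$ and radius $r(o)/2$ are disjoint.

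Call $o$ *loose* if $\operatorname{dist}(o,A)\ge\eta r(o)$, and let $\ell$ be the number of loose centers. If $o$ is not loose, then $B_o$ meets $A$. Call such an $o$ *matched* if $B_o$ contains exactly one point $\bar o$ of $A$. In that case $|o-\bar o|<\eta r(o)$.

Suppose $k_1$ centers are matched and $k_2$ are neither matched nor loose. Counting points of $A$ in the balls gives $k_1+2k_2\le k=k_1+k_2+\ell$. So $k_2\le\ell$, and at most $2\ell$ centers are unmatched.

*Step 1: replace each matched $o$ by $\bar o$.* Fix a matched $o$, write $r=r(o)$, and define
$$\begin{aligned}
I_o&=\{j:\sigma(j)=\bar o,\ \sigma^*(j)=o\},\\
J_o&=\{j:\sigma(j)=\bar o,\ \sigma^*(j)\ne o\},\\
J_o^*&=\{j:\sigma(j)\ne\bar o,\ \sigma^*(j)=o\}.
\end{aligned}$$

For $j\in J_o$ we have $|j-o|\ge r/2$, so $|j-\bar o|\ge r/5$. Hence
$$|j-o|^p\le(1+5\eta)^p|j-\bar o|^p\le(1+13\eta)d_j^p .$$

Every point of $A\setminus\{\bar o\}$ lies outside $B_o$, so its distance from $\bar o$ is at least $2r/5$. For $j\in J_o^*$ this gives $|j-\bar o|\ge r/5$, and so $|j-o|\ge r/10$. Hence
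$$|j-\bar o|^p\le(1+10\eta)^p|j-o|^p\le(1+30\eta)(d_j^*)^p .$$

Stability of $A$ under swapping $\bar o$ for $o$, together with the bound for $J_o$, gives
$$\sum_{j\in I_o}\big(|j-\bar o|^p-|j-o|^p\big)\le\frac\eta k\operatorname{cost}(A)+13\eta\sum_{j\in J_o}d_j^p .$$

Now move the clients in $I_o\cup J_o^*$ from $o$ to $\bar o$, for every matched $o$. Summing over $o$, the total increase in cost is at most $14\eta\operatorname{cost}(A)+30\eta\,\mathrm{OPT}$.

*Step 2: delete some loose centers.* Consider the graph on $S^*$ with edges $\{o,\nu(o)\}$. Every subgraph has at most as many edges as vertices, so the graph is 3-colorable. It therefore has an independent set $Q$ of at least $\ell/3$ loose centers.

If we delete $o\in Q$, we send its clients to $\nu(o)$, or to the replacement of $\nu(o)$ if $\nu(o)$ is matched. By independence, this target is never deleted. Since $r(\nu(o))\le r(o)$, the target lies within $(1+\eta)r(o)$ of $o$.

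For a client $j$ of a loose center $o$,
$$r(o)\le\operatorname{dist}(o,A)/\eta\le(d_j^*+d_j)/\eta .$$
Its new distance is thus at most $(2/\eta)(d_j^*+d_j)$, and its new cost is at most $8\eta^{-2}\big((d_j^*)^p+d_j^p\big)$. Summed over all clients of all centers in $Q$, this is at most $8\eta^{-2}(\mathrm{OPT}+\operatorname{cost}(A))$.

Delete the $\lfloor\eta^3\ell/3\rfloor$ centers of $Q$ that are cheapest to delete. They form at most an $\eta^3$ fraction of $Q$, so the cost rises by at most $8\eta(\mathrm{OPT}+\operatorname{cost}(A))$.

The resulting set $S$ has the stated size and cost. It contains the $k_1\ge k-2\ell$ points $\bar o$ of $A$, so $|S\triangle A|\le4\ell$. ∎

### 5.3 Proof of Theorem 1

**The discrete problem.** Put $\delta=\eta^3/24$ and $\ell_0=6\eta^{-3}(1+30\delta^{-3})$. Compute a stable set $A$, and return the cheapest of the following candidates.

1. Every nonempty $S\subseteq\mathcal F$ with $|S|\le k$ and $|S\triangle A|\le4\ell_0$.
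2. For each integer $\ell$ with $\ell_0<\ell\le k$, minimize $\operatorname{val}(x)$, to within a factor $1+\eta$, over the fractional solutions satisfying
$$y(\mathcal F)\le k-\lfloor\eta^3\ell/3\rfloor,\qquad\sum_{f\in A}(1-y_f)+\sum_{f\notin A}y_f\le4\ell .$$
If this linear program is feasible, round its solution by Lemma 5.

For fixed $\eta$, this takes polynomial time.

In item 2, the second constraint implies $\Theta_0\le4\ell$. The rounded set therefore has size at most
$$k-\frac{\eta^3\ell}3+1+\frac{\eta^3\ell}6+\frac{30}{\delta^3}\le k,$$
because $\ell>\ell_0$. So every candidate is feasible.

Take $S$ and $\ell$ from Lemma 7. By Lemma 6, $\operatorname{cost}(S)\le(1+O(\eta))\mathrm{OPT}$. If $\ell\le\ell_0$, then $S$ is itself a candidate. Otherwise $S$ gives a feasible solution of the linear program for $\ell$, and the corresponding candidate costs at most $(1+O(\eta))(5/3)^p\,\mathrm{OPT}$. Taking $\eta$ to be a small enough multiple of $\varepsilon$ proves the discrete case.

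**The continuous problem.** We use the sampling argument of [13], with weights. Let $t=\lceil1/\eta\rceil$, and let $\mathcal F$ consist of the means of all multisets of $t$ clients. This set has polynomial size.

Let $c$ be an optimal center for a cluster $C$. If $c$ is a client, then $c\in\mathcal F$. Otherwise put $\rho_j=|j-c|>0$. Optimality of $c$ gives $\sum_{j\in C}\rho_j^{p-2}(j-c)=0$.

Let $\hat c\in\mathcal F$ be the mean of $t$ independent samples from $C$, drawn with probabilities proportional to $\rho_j^{p-2}$. Then $\mathbb E\hat c=c$, and
$$V:=\mathbb E|\hat c-c|^2=\frac{\sum_{j\in C}\rho_j^p}{t\sum_{j\in C}\rho_j^{p-2}} .$$
By Jensen's inequality and concavity of $s\mapsto s^{p/2}$,
$$\mathbb E\sum_{j\in C}|j-\hat c|^p\le\sum_{j\in C}(\rho_j^2+V)^{p/2}\le\sum_{j\in C}\Big(\rho_j^p+\frac p2\rho_j^{p-2}V\Big)\le\Big(1+\frac1t\Big)\sum_{j\in C}\rho_j^p .$$
Restricting centers to $\mathcal F$ thus loses a factor of at most $1+\eta$, and the discrete case applies. ∎

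## 6. Two further results

### 6.1 Facility location

In uncapacitated facility location there is no bound $k$, and each facility has an opening cost. We minimize the total opening cost plus $\sum_j\operatorname{dist}(j,O)$. The standard augmentation argument turns Theorem 2 into the following bound.

**Corollary 8.** Euclidean uncapacitated facility location has a randomized $1.4326$-approximation algorithm.

*Proof.* Let $(x,y)$ be a solution of the standard linear relaxation, and round $y$ by Theorem 2. Independently, give each $f$ a Poisson clock of rate $y_f$, and also open $f$ if its clock rings by time $t$. The expected opening cost is at most $1+t$ times the fractional opening cost.

For a client $j$, thin the clocks to rates $x_{jf}$. With probability $1-e^{-t}$ a thinned clock rings by time $t$, and the first one to ring has distribution $x_j$. Otherwise, use the set from Theorem 2. The expected connection cost is at most $1-e^{-t}+\frac53e^{-t}$ times the fractional connection cost.

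At $t=0.43257$, both factors are below $1.4326$. ∎

### 6.2 The Peng–Wei certificate on arbitrary data

Let $p=2$ and write $D_{ij}=|i-j|^2$ for clients $i,j$. The Peng–Wei relaxation [16] is
$$\mathrm{SDP}=\min\Big\{\tfrac12\operatorname{Tr}(DX):\ X\succeq0,\ X\ge0,\ X\mathbf 1=\mathbf 1,\ \operatorname{Tr}X=k\Big\}.$$
Its value is a lower bound on the continuous optimum OPT. The paper [12] proves equality, with high probability, for separated planted clusters.

**Proposition 9.** Let $X$ be feasible. Take the clients as facilities and put $y_j=X_{jj}$. Then there is a fractional solution $(x,y)$ with $\operatorname{val}(x)\le\frac52\operatorname{Tr}(DX)$.

*Proof.* Let $r_i$ be the least radius of a closed ball around $i$ with $y$-mass at least $1$. Then $|r_i-r_j|\le|i-j|$. Put $M_{ij}=(r_i^2-D_{ij})_+$. Assigning $i$ to its nearest unit of mass costs $r_i^2-\sum_jy_jM_{ij}$.

Since $X\succeq0$, we have $X_{ij}\le\sqrt{y_iy_j}$. Therefore
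$$\sum_{i,j}y_jM_{ij}=\frac12\sum_{i,j}(y_jM_{ij}+y_iM_{ji})\ge\sum_{i,j}X_{ij}\sqrt{M_{ij}M_{ji}} .$$
Using $X\mathbf 1=\mathbf 1$, we obtain
$$\operatorname{val}(x)\le\sum_{i,j}X_{ij}\Big[\frac{r_i^2+r_j^2}2-\sqrt{M_{ij}M_{ji}}\Big].$$

Since $X\geq 0$, it remains to bound each bracket by $\frac52\rho^2$, where $\rho=|i-j|$. If $\min(r_i,r_j)\le\rho$, then $\max(r_i,r_j)\le2\rho$, and the bound follows.

Otherwise the bracket equals $\rho^2+\frac12\big(\sqrt{M_{ij}}-\sqrt{M_{ji}}\big)^2$. The function $r\mapsto\sqrt{r^2-\rho^2}$ is increasing and concave on $[\rho,\infty)$. It therefore changes by at most $\sqrt3\rho$ on an interval of length at most $\rho$, which gives the bound. ∎

Apply Theorem 2 to the diagonal of an optimal $X$. (If clients coincide, add their $y$-values and cap the sum at $1$.) This opens at most $k$ centers in expectation, at expected cost at most $\frac{125}9\,\mathrm{SDP}$.

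For a hard budget, we use the theorem of Ahmadian et al. [1] that the standard linear relaxation of discrete Euclidean $k$-means has integrality gap less than $6.36$. Together with Proposition 9, it gives
$$\mathrm{SDP}\le\mathrm{OPT}\le32\,\mathrm{SDP}$$
for every data set, every $k$ and every dimension.

## 7. Limitations

The running time in Theorem 1 is polynomial with an exponent $\mathrm{poly}(1/\varepsilon)$, far from the quasilinear time sought in [12].

We do not claim that $25/9$ is optimal. In the odd-integer example of Section 1, our potential with a general parameter $\alpha\in[1,9]$ has initial drift $(9-\alpha)/4-(\alpha-1)$. It therefore cannot prove a factor below $13/5$ for this algorithm. Under the Johnson Coverage Hypothesis, discrete Euclidean $k$-means and $k$-median are hard to approximate within $1.73$ and $1.27$, respectively [9].
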